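\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,thm-restate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}

\title{Approximate minimum cuts and constant-factor sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every fixed $\alpha$, each $\alpha$-approximate minimum cut of a connected graph splits into a constant number of blocks, all of which are cliques of a single sparse graph on the edge set. This removes the logarithmic factor from the usual sampling argument: a sample with constant oversampling covers all $\alpha$-approximate minimum cuts after a repair of negligible cost. As consequences, we obtain a constant-factor approximation for $(p,q)$-flexible graph connectivity, with one constant for all $p$ and $q$; constant-factor approximations for covering an arbitrary family of $\alpha$-approximate minimum cuts and for bulk-robust spanning subgraphs with scenarios of bounded size; and an $O(\log\log k)$-approximation for the capacitated $k$-edge-connected spanning subgraph problem.
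\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected graph, possibly with parallel edges, and let $c:E\to\R_+$ be positive edge costs. For disjoint $A,B\subseteq V$, we write $E(A,B)$ for the set of edges between $A$ and $B$, and $c(A,B)$ for their total cost. For $U\subseteq V$, we write $\overline U:=V\setminus U$, $\delta(U):=E(U,\overline U)$, and $d(U):=c(U,\overline U)$. Let $\lambda$ be the least value of $d(U)$ over non-empty proper subsets $U$. A cut $(U,\overline U)$ is an \emph{$\alpha$-approximate minimum cut} if $d(U)\le\alpha\lambda$.

An $n$-vertex graph has $n^{O(\alpha)}$ such cuts. There are several proofs of this fact \cite{KS96,NNI97,Kar00,BCW23}, and sharp exponents are known \cite{Kar00,CX26}. Its main use is in a union bound: if edges are sampled so that every cut expects $\Omega(\log n)$ of them, then every cut receives roughly its share \cite{Kar99}. In network design, this step turns a fractional solution into an integral one and loses a factor of $\log n$ \cite{CCKK15,BCHI24,IV25}. A better count cannot remove the loss, since a cycle has $n^{\Theta(\alpha)}$ approximate minimum cuts. However, the cuts of a cycle are all assembled from just $n$ pieces. The cactus representation \cite{DKL76} and the polygon representation \cite{BG08} give compact descriptions in general graphs for $\alpha=1$ and for $\alpha<6/5$.

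In this work, we show that the approximate minimum cuts are assembled from few pieces for \emph{every} $\alpha$, in a sense that is strong enough to avoid the global union bound. Suppose that each edge $e$ is assigned a set $\Gamma(e)\subseteq E$. Two edges $e$ and $f$ are \emph{neighbors} if $f\in\Gamma(e)$ or $e\in\Gamma(f)$. A set of edges is a \emph{clique} if every two distinct edges in it are neighbors. Our structural result is the following.

\begin{restatable}{theorem}{thmStructure}\label{thm:structure}
For every $\alpha\ge1$, there is a constant $K$ with the following property. In every connected graph $G=(V,E)$ with positive edge costs, there exist sets $\Gamma(e)\subseteq E$, $e\in E$, each of cost at most $K\lambda$, such that for every $\alpha$-approximate minimum cut $(U,\overline U)$, each of $U$ and $\overline U$ can be partitioned into at most $K$ parts so that
\begin{enumerate}[(i)]
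\item every part has cut value at most $K\lambda$, and
\item $E(A,B)$ is a clique for every part $A\subseteq U$ and every part $B\subseteq\overline U$.
\end{enumerate}
\end{restatable}

For example, with unit costs the neighbor graph has only $O_\alpha(\lambda)$ times as many edges as vertices, and the same holds for all of its subgraphs. Yet every $\alpha$-approximate minimum cut is a union of $O_\alpha(1)$ of its cliques.

Our second result is a sampling theorem in which $n$ does not appear. A \emph{link} is an edge on the vertex set $V$ that need not belong to $G$. For a set $L$ of links, $\delta_L(U)$ denotes the set of links in $L$ with exactly one end in $U$. For a vector $p$ indexed by links, $p(S):=\sum_{e\in S}p_e$.

\begin{restatable}{theorem}{thmSampling}\label{thm:sampling}
For every $\alpha\ge1$, there is a constant $C$ with the following property. Let $G$ be a connected graph with positive edge costs, $L$ be a finite set of links, $p\in[0,1]^L$, and $s\ge1$. Let $R$ contain each link $e$ independently with probability $p_e$. Then, there is a random set $Q\subseteq L$, jointly distributed with $R$, such that $\Pr[e\in Q]\le \exp(-s)\,p_e$ for every link $e$ and, with probability one,
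\[
|\delta_{R\cup Q}(U)|\ \ge\ \tfrac14\,p(\delta_L(U))-Cs
\]
for every $\alpha$-approximate minimum cut $(U,\overline U)$ of $G$.
\end{restatable}

We apply Theorem \ref{thm:sampling} to four network design problems. In each of them, we are given a set $L$ of links with non-negative prices, and we seek a cheapest subset $F\subseteq L$ that meets the stated condition.
\begin{enumerate}[(a)]
\item \emph{Covering approximate minimum cuts.} A graph $G$ is given, together with an arbitrary integer demand $f(U)\ge0$ for each of its $\alpha$-approximate minimum cuts. We require $|\delta_F(U)|\ge f(U)$ for these cuts.
\item \emph{$(p,q)$-flexible graph connectivity.} Each link is safe or unsafe. We require that $(V,F)$ remains $p$-edge-connected after the deletion of any set of at most $q$ unsafe links. Equivalently, every cut contains at least $p$ safe links of $F$ or at least $p+q$ links of $F$.
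\item \emph{Bulk-robust spanning subgraph.} A non-empty list of scenarios is given, each a set of at most $q$ links. We require that $(V,F)$ remains connected after the deletion of any one scenario.
\item \emph{Capacitated $k$-edge-connected spanning subgraph.} Each link has a positive integer capacity. We require that every cut of $(V,F)$ has capacity at least $k$.
\end{enumerate}

\begin{restatable}{theorem}{thmApprox}\label{thm:approx}
Problems (a)--(d) have randomized algorithms that run in expected polynomial time, always return a feasible solution if one exists, and have the following expected approximation ratios:
\begin{enumerate}[(a)]
\item $O_\alpha(1)$, for every fixed $\alpha$;
\item an absolute constant, with $p$ and $q$ part of the input;
\item $O_q(1)$, for every fixed $q\ge1$;
\item $O(\log\log(k+2))$, with $k$ part of the input.
\end{enumerate}
\end{restatable}

Flexible graph connectivity was introduced in \cite{AHM22} for $p=q=1$ and in \cite{BCHI24} in general. Constant ratios have been obtained when $p$ or $q$ takes certain small values \cite{BCHI24,BCGI23,CJ23,BCKS25}. For general $p$ and $q$, the best ratio that we know of is $O(\log n)$, due to Ibrahimpur and V\'egh \cite{IV25}. For (d), the best ratios that we know of are $O(\log n)$ \cite{CCKK15} and $O(\log k)$ \cite{BCKS25}. Problem (c) has a logarithmic approximation in general graphs \cite{ASZ15}, and one whose ratio depends only on $q$ in planar graphs \cite{Adj15}. For (a), a constant ratio is known when \emph{all} cuts below a threshold have demand one \cite{BCGI23}. That result uses uncrossing, which is not available for arbitrary demands.

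\begin{remark}
The repair set $Q$ cannot be omitted. Let $G$ be the unit-cost $n$-cycle, and place $2m$ links parallel to each edge, each with probability $1/2$. Every minimum cut expects $2m$ links. However, if $m=o(\log n)$, then with high probability two positions receive no link, and so $R$ misses a minimum cut.
\end{remark}

\begin{remark}
The constant $K$ must grow with $\alpha$. In a large unit-cost star, any $\lfloor\alpha\rfloor$ edges form an $\alpha$-approximate minimum cut, and they can be chosen so that no two are neighbors. Our constants are large, and we do not optimize them. Our algorithms never compute $\Gamma$ or $Q$. They solve a linear program, sample from its solution, and repeat.
\end{remark}

Theorem \ref{thm:structure} is motivated by a result of Beideman, Chandrasekaran, and Wang \cite{BCW23}, who showed that every $\alpha$-approximate minimum cut is determined by $O(\alpha)$ terminals. This suggests that the edges of the cut should also come from a bounded number of places. Our proof does not use their uncrossing argument. We first build a laminar family in which every approximate minimum cut is lopsided at every member. This is in the spirit of the unbreakable tree decompositions of Cygan et al.\ \cite{CLPPS19}. The difficulty is that a cut can still run along an arbitrarily long chain of the family and pick up a little cost at each step; one may think of cutting a long ladder lengthwise through its cheap rungs. To handle this, we keep for each member a bounded list of ancestors that stand in for all of its ancestors. The pruning rule for these lists is borrowed from the smooth histograms of Braverman and Ostrovsky \cite{BO07}. To derive Theorem \ref{thm:sampling}, we use the quasi-uniform sampling method of Varadarajan \cite{Var10}, as developed in \cite{CGKS12,BP16}. To derive Theorem \ref{thm:approx}, we use knapsack-cover inequalities in the manner of \cite{CFLP00,CCKK15,IV25}, and for (d) the split into large and small capacities from \cite{CGK10,BP14}.

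\subsection{Preliminaries}

For $Z\subseteq V$, let $E[Z]$ be the set of edges \emph{inside} $Z$, that is, with both ends in $Z$. For fixed $\alpha$, the $\alpha$-approximate minimum cuts can be listed in polynomial time \cite{NNI97,BCW23}. Until the end of Section \ref{sec:sampling}, we scale the costs of $G$ so that $\lambda=1$. Let
\[
\cU_\alpha:=\{U\subseteq V: d(U)\le\alpha\}.
\]

We need two standard facts about a set family of VC-dimension at most $D$. The family has at most $(N+1)^D$ distinct intersections with any set of $N$ points \cite{Sau72,She72}. Also, for every probability measure $\mu$ on the points and every $\epsilon\in(0,1)$, a subfamily whose pairwise symmetric differences all have measure more than $\epsilon$ has size $O_D(\epsilon^{-D})$ \cite{Hau95}.

\begin{lemma}\label{lem:vc}
The VC-dimension of $\cU_\alpha$ is bounded by a function of $\alpha$.
\end{lemma}
\begin{proof}
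Suppose that $2^m$ vertices are shattered, where $m\ge1$. Label them by the subsets of $[m]$, and let $U_i\in\cU_\alpha$ contain exactly those whose label contains $i$. The Venn diagram of $U_1,\ldots,U_m$ has $2^m$ non-empty cells. Each cell has cut value at least $1$, and these values add up to at most $2\alpha m$. Hence $2^m\le2\alpha m$, which bounds $m$.
\end{proof}

An edge inside $Z$ is \emph{weak in $Z$} if it crosses some cut of the induced subgraph $G[Z]$ of value at most $1/4$. Let $W(Z)$ be the set of these edges. We note that $W(V)=\emptyset$ and that
\begin{equation}\label{eq:mono}
W(Z)\cap E[Z']\subseteq W(Z')\qquad\text{for all } Z'\subseteq Z.
\end{equation}
The next bound is a variant of the bound of Bencz\'ur and Karger on edges of low strength \cite{BK15}.

\begin{lemma}\label{lem:weak}
For every $Z\subseteq V$, we have $c(W(Z))\le d(Z)/2$.
\end{lemma}
\begin{proof}
Start with the single part $Z$. As long as some part induces a subgraph with a cut of value at most $1/4$, split the part along that cut. Suppose that we end with $N$ parts, and let $x$ be the total cost of the edges between different parts. Then $x\le N/4$. By \eqref{eq:mono}, no edge of $W(Z)$ is inside a final part, so $c(W(Z))\le x$. If $N\le1$, then $x=0$. Otherwise, every part has cut value at least $1$ in $G$, and hence $4x\le N\le d(Z)+2x$.
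\end{proof}

\section{Proof of Theorem \ref{thm:structure}}\label{sec:structure}

In this section, a quantity is \emph{bounded} if it is at most a function of $\alpha$. For $U,Y\subseteq V$, let
\[
h_U(Y):=c(\delta(U)\cap E[Y]).
\]
We will construct a laminar family, then a list of ancestors for each of its members, and finally the sets $\Gamma(e)$.

We build the laminar family $\cL$ from the top, starting with $V$. Let $Y\in\cL$ with $|Y|\ge2$. A partition of $Y$ is \emph{admissible} if it has at least two parts and every part is a singleton or has cut value at most $4\alpha$ in $G$. The partition into singletons is admissible. We choose an admissible partition that minimizes the sum of the cut values of its parts, and we add these parts to $\cL$ as the \emph{children} of $Y$. A member $X\in\cL$ is \emph{narrow} if $d(X)\le6\alpha$. Every member with at least two vertices has cut value at most $4\alpha$ and is therefore narrow.

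\begin{lemma}\label{lem:lopsided}
Let $Y\in\cL$ and $U\in\cU_\alpha$ be such that $Y\cap U$ and $Y\setminus U$ are non-empty. Then, one of these two sets intersects at most $6\alpha$ children of $Y$, and all the children that it intersects are narrow.
\end{lemma}
\begin{proof}
We have $d(Y\cap U)+d(Y\setminus U)=d(Y)+2h_U(Y)\le6\alpha$. Let $A$ be one of the two sets with $d(A)\le3\alpha$. For each child $P$ of $Y$, let
\[
a_P:=c(P\cap A,\,P\setminus A)\quad\text{and}\quad b_P:=c(P\cap A,\,V\setminus P).
\]
Then $\sum_Pa_P\le\alpha$, $d(P\cap A)=a_P+b_P$, and $d(P\setminus A)=d(P)+a_P-b_P$. Call $P$ \emph{good} if $a_P\le b_P$ and \emph{bad} otherwise. Let $A'$ be the union of the sets $P\cap A$ over the good children $P$. Then
\[
d(A')\le d(A)+\sum_{P\text{ bad}}b_P\le4\alpha.
\]
Consider the partition of $Y$ into $A'$, the sets $P\setminus A$ for good $P$, and the bad children, with empty sets discarded. No part equals $Y$, and $d(P\setminus A)\le d(P)$ for good $P$. Hence this partition is admissible. By the choice of the children, we have $d(A')+\sum_{P\text{ good}}(a_P-b_P)\ge0$. Since $b_P<a_P$ for bad $P$, it follows that $\sum_Pb_P\le4\alpha+\sum_Pa_P\le5\alpha$. Therefore,
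\[
\sum_Pd(P\cap A)\le6\alpha.
\]
Every child that intersects $A$ contributes at least $1$ to this sum, so there are at most $6\alpha$ such children. If such a child $P$ is a singleton, then $d(P)=d(P\cap A)\le6\alpha$. So all of them are narrow.
\end{proof}

Next, we define the lists. For members $X\subseteq Z$ of $\cL$ and for $U\in\cU_\alpha$, let
\[
g_U(X,Z):=\min\{h_{U'}(Z)-h_{U'}(X):\ U'\subseteq V,\ U'\cap X=U\cap X\}.
\]
This is the least cost of extending the cut from $X$ to $Z$. It lies between $0$ and $\alpha$, and it does not decrease when $Z$ grows. For members $X\subseteq Z\subseteq Z'$, we say that $Z$ and $Z'$ are \emph{$X$-close} if
\[
g_U(X,Z')\le g_U(X,Z)+1/8\qquad\text{for all }U\in\cU_\alpha.
\]
For each $X\in\cL$, we define a chain $\Lambda(X)$ of members that contain $X$. Let $\Lambda(V):=\{V\}$. For $X\ne V$, start with the list of the parent of $X$ and add $X$ to it. As long as the list has three consecutive members $Z_1\subsetneq Z_2\subsetneq Z_3$ such that $Z_1$ and $Z_3$ are $X$-close, delete $Z_2$. The resulting list is $\Lambda(X)$. It contains both $X$ and $V$.

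\begin{lemma}\label{lem:short}
The size of $\Lambda(X)$ is bounded for every narrow $X\in\cL$.
\end{lemma}
\begin{proof}
We may assume that $X\neq V$. Give each $v\in X$ the measure $\mu(v):=c(\{v\},V\setminus X)$, and give the other vertices measure zero. The total measure is $d(X)\le6\alpha$. Moving a vertex $v\in X$ to the other side of a cut changes the cost of the cut within $E[Z]\setminus E[X]$ by at most $\mu(v)$. Hence,
\begin{equation}\label{eq:lip}
|g_U(X,Z)-g_{U'}(X,Z)|\le\mu(U\triangle U')\qquad\text{for all }U,U'\in\cU_\alpha.
\end{equation}
Let $\mathcal M$ be a maximal subfamily of $\cU_\alpha$ whose pairwise symmetric differences have measure more than $1/32$. Its size is bounded, by Lemma \ref{lem:vc} and the packing bound.

Let $Z_0\subsetneq Z_1\subsetneq\cdots\subsetneq Z_m$ be the members of $\Lambda(X)$. For $0\le i<\lfloor m/2\rfloor$, the members $Z_{2i}$ and $Z_{2i+2}$ are not $X$-close. By \eqref{eq:lip} and the maximality of $\mathcal M$, some $U\in\mathcal M$ satisfies
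\[
g_U(X,Z_{2i+2})>g_U(X,Z_{2i})+1/16.
\]
A fixed $U$ can satisfy this for at most $16\alpha$ values of $i$. Thus $\lfloor m/2\rfloor\le16\alpha|\mathcal M|$.
\end{proof}

For members $X\subseteq Y$, let $\tau_Y(X)$ be the smallest member of $\Lambda(X)$ that contains $Y$. When we descend from $Y$, only proper subsets of $Y$ are added to the list. Hence $\tau_Y(X)\in\Lambda(Y)$, and $\tau_Y(X)$ can only grow as $X$ shrinks. The next lemma says that $\tau_Y(X)$ can stand in for $Y$.

\begin{lemma}\label{lem:extend}
Let $X\subseteq Y$ be members of $\cL$, let $Z:=\tau_Y(X)$, and let $U\in\cU_\alpha$. Then, there exists $U'\subseteq V$ with $U'\cap X=U\cap X$ and $h_{U'}(Z)\le h_U(Y)+1/8$.
\end{lemma}
\begin{proof}
If $Z=Y$, take $U':=U$. Otherwise, let $X'$ be the largest member with $X\subseteq X'\subseteq Y$ and $\tau_Y(X')=Z$. Then $X'\neq Y$, and some deletion in the construction of $\Lambda(X')$ made $Z$ the smallest member of the list that contains $Y$. In the triple $Z_1\subsetneq Z_2\subsetneq Z_3$ of that deletion, we have $Z_1\subsetneq Y\subseteq Z_2$ and $Z_3=Z$. Let $U'$ attain the minimum in the definition of $g_U(X',Z)$. It agrees with $U$ on $X'\supseteq X$. Since $Z_1$ and $Z$ are $X'$-close,
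\[
h_{U'}(Z)=h_U(X')+g_U(X',Z)\le h_U(X')+g_U(X',Z_1)+\tfrac18\le h_U(Z_1)+\tfrac18\le h_U(Y)+\tfrac18.\qedhere
\]
\end{proof}

We are ready to define the sets $\Gamma(e)$. The \emph{bag} of a narrow member $X$ is
\[
B(X):=\delta(X)\ \cup\ W(X)\ \cup\bigcup_{Z\in\Lambda(X)}W(Z\setminus X).
\]
Let $\gamma:=1/(392\alpha^2)$. The \emph{tie graph} of a member $Y$ has the narrow children of $Y$ as its vertices, and two of them, $P$ and $P'$, are adjacent if $c(P,P')\ge\gamma$. Its maximum degree is at most $6\alpha/\gamma$.

For an edge $e$, let $Y_1(e)$ be the smallest member that contains both ends of $e$. Let $Y_2(e)$ be the smallest member that contains both ends of $e$ and in which $e$ is not weak. By \eqref{eq:mono}, the edge $e$ is weak in a member $X$ if and only if $Y_1(e)\subseteq X\subsetneq Y_2(e)$. The \emph{homes} of $e$ are
\begin{itemize}
\item the narrow children of $Y_1(e)$ that contain an end of $e$, and
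\item the narrow children of $Y_2(e)$ that are within distance $7\alpha$, in the tie graph of $Y_2(e)$, of a narrow child that contains an end of $e$.
\end{itemize}
We let $\Gamma(e)$ be the union of the bags of the homes of $e$.

\begin{proposition}\label{prop:cost}
The cost of $\Gamma(e)$ is bounded for every edge $e$.
\end{proposition}
\begin{proof}
Tie graphs have bounded degree, so $e$ has a bounded number of homes. Let $X$ be one of them. We have $d(Z\setminus X)\le10\alpha$ for every $Z\in\Lambda(X)$. Lemma \ref{lem:weak} gives $c(B(X))\le9\alpha+5\alpha|\Lambda(X)|$, which is bounded by Lemma \ref{lem:short}.
\end{proof}

We now exhibit three kinds of cliques.

\begin{lemma}\label{lem:easy}
For every narrow $X\in\cL$, the sets $\delta(X)$ and $W(X)$ are cliques.
\end{lemma}
\begin{proof}
Let $e,f\in\delta(X)$. Both $Y_1(e)$ and $Y_1(f)$ properly contain $X$, so we may assume that $Y_1(e)\subseteq Y_1(f)$. The child $X'$ of $Y_1(e)$ that contains $X$ is narrow, and so it is a home of $e$. The edge $f$ has an end in $X'$ and is not inside $X'$. Hence $f\in\delta(X')\subseteq\Gamma(e)$.

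Let $e,f\in W(X)$. Both $Y_2(e)$ and $Y_2(f)$ properly contain $X$, so we may assume that $Y_2(e)\subseteq Y_2(f)$. The child $X'$ of $Y_2(e)$ that contains $X$ is a home of $e$. Since $X\subseteq X'\subsetneq Y_2(f)$, we have $f\in W(X')\subseteq\Gamma(e)$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $X_0\subsetneq X_1\subsetneq\cdots\subsetneq X_r$ be narrow members, each a child of the next, and let $Z$ belong to $\Lambda(X_i)$ for all $i$. Let $U\in\cU_\alpha$ and $D:=\delta(U)\cap E[X_r\setminus X_0]$. If $c(D)\le1/8$ and $D\subseteq W(Z\setminus X_0)$, then $D$ is a clique.
\end{lemma}
\begin{proof}
Let $e,f\in D$. Call an index $i$ \emph{clean} if each of $e$ and $f$ that is inside $X_i$ is weak in $X_i$. The index $0$ is clean. If $r$ is clean, then $e,f\in W(X_r)$, and we are done by Lemma \ref{lem:easy}. Otherwise, choose $i$ such that $i$ is clean and $i+1$ is not. Write $X:=X_i$ and $Y:=X_{i+1}$. By symmetry, we may assume that $e$ is inside $Y$ and is not weak in $Y$.

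We first check that $f\in B(X)$. If $f$ has two ends in $X$, then $f\in W(X)$ because $i$ is clean. If it has one end in $X$, then $f\in\delta(X)$. If it has none, then $f\in W(Z\setminus X)$ by \eqref{eq:mono}. So it suffices to show that $X$ is a home of $e$.

If $e$ has two ends in $X$, then $e$ is weak in $X$ and not in $Y$, so $Y_2(e)=Y$. If $e$ has exactly one end in $X$, then $Y_1(e)=Y$. In both cases, $X$ is a home of $e$.

It remains to consider an edge $e$ inside $Y\setminus X$. We note that $h_U(Y\setminus X)\le c(D)\le1/8$. Thus, if $e$ is inside a child of $Y$, then it is weak in that child. Hence $Y_2(e)=Y$. Let $A\in\{Y\cap U,Y\setminus U\}$ be given by Lemma \ref{lem:lopsided}. Let $\cP$ consist of $X$ and the children of $Y$ that intersect $A$. These are at most $7\alpha$ narrow children. Consider the subgraph of the tie graph of $Y$ induced by $\cP$, and let $\cK$ be the component of the child that contains the end of $e$ in $A$. If $X\in\cK$, then $X$ is a home of $e$.

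Suppose that $X\notin\cK$. Let $A'$ be the set of vertices of $A$ that lie in members of $\cK$. An edge between $A'$ and $Y\setminus A'$ either joins a member of $\cK$ to a member of $\cP\setminus\cK$, or it belongs to $\delta(U)\cap E[Y\setminus X]$. Therefore,
\[
c(A',Y\setminus A')\le(7\alpha)^2\gamma+\tfrac18=\tfrac14.
\]
The edge $e$ crosses this cut of $G[Y]$. So $e$ is weak in $Y$, a contradiction.
\end{proof}

We complete the proof by covering each approximate minimum cut with cliques of these kinds.

\thmStructure*
\begin{proof}
The sets $\Gamma(e)$ have bounded cost by Proposition \ref{prop:cost}. Let $(U,\overline U)$ be an $\alpha$-approximate minimum cut. The \emph{level} of a member $Y\in\cL$ is $\lfloor8h_U(Y)\rfloor$, and $Y$ is \emph{heavy} if its level is positive. The set $V$ is heavy. Heavy members are not singletons, so they are narrow.

The value $h_U(Y)$ is at least the sum of the values of $h_U$ over the children of $Y$. So a heavy member has at most one child of the same level. By joining each heavy member to such a child, we partition the heavy members into chains. The largest members of two different chains of the same level are disjoint. Hence there are at most $8\alpha$ chains of each level, and at most $64\alpha^2$ chains in total. We split a chain with largest member $Y$ into \emph{runs}, which are the maximal subchains on which $\tau_Y$ is constant. Each run consists of consecutive members, and the chain has at most $|\Lambda(Y)|$ runs. By Lemma \ref{lem:short}, the total number of runs is bounded.

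Consider a run $X_0\subsetneq\cdots\subsetneq X_r$ of a chain with largest member $Y$, and let $Z$ be the value of $\tau_Y$ on the run. Let $A\in\{X_0\cap U,X_0\setminus U\}$ be given by Lemma \ref{lem:lopsided}, and let $\cP$ be the set of children of $X_0$ that intersect $A$. We associate the following sets with the run:
\begin{enumerate}[(1)]
\item $\delta(X_0)$, and $\delta(P)$ for each $P\in\cP$;
\item $\delta(U)\cap E[P]$ for each $P\in\cP$ that is not heavy;
\item $D:=\delta(U)\cap E[X_r\setminus X_0]$.
\end{enumerate}
A set of type (2) is contained in $W(P)$. So the sets of types (1) and (2) are cliques by Lemma \ref{lem:easy}. Since $X_0$ and $Y$ have the same level, we have $c(D)\le h_U(Y)-h_U(X_0)<1/8$. Lemma \ref{lem:extend}, applied to $X_r\subseteq Y$, gives a set $U'$ that agrees with $U$ on $X_r$ and satisfies
\[
h_{U'}(Z\setminus X_0)\le h_{U'}(Z)-h_{U'}(X_0)\le h_U(Y)+\tfrac18-h_U(X_0)<\tfrac14.
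\]
As $D\subseteq\delta(U')$, this shows that $D\subseteq W(Z\setminus X_0)$. So $D$ is a clique by Lemma \ref{lem:chain}.

These cliques, taken over all runs, cover $\delta(U)$. Indeed, let $e\in\delta(U)$. Let $X_i$ be the smallest heavy member that contains both ends of $e$, and use the notation above for its run. If $i\ge1$, then $e$ is inside $X_r$ and not inside $X_0$, so $e\in\delta(X_0)\cup D$. If $i=0$, then let $P\in\cP$ contain the end of $e$ in $A$. Either $e\in\delta(P)$, or $e$ is inside $P$. In the latter case $P$ is not heavy, so $e$ lies in a set of type (2).

Finally, collect $X_0$, $X_r$, and the members of $\cP$ from every run. This gives a bounded number $m$ of narrow members. Partition $V$ into the non-empty cells of the Venn diagram of these members and $U$. By laminarity, each of $U$ and $\overline U$ has at most $m+1$ cells. Every cell has cut value at most $(6m+1)\alpha$. Whether an edge belongs to a given set of type (1), (2), or (3) depends only on the cells that contain its ends. Hence all edges between a cell of $U$ and a cell of $\overline U$ lie in one clique.
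\end{proof}

\section{Proof of Theorem \ref{thm:sampling}}\label{sec:sampling}

We first treat the case in which every link has probability $1/2$, with a small relative error. The theorem will follow by repeated halving.

\begin{lemma}\label{lem:half}
For every $\alpha\ge1$, there is a constant $C_0$ with the following property. Let $H$ be a finite set of links, $0<\eta<1$, and $s\ge1$. Let $H'$ contain each link of $H$ independently with probability $1/2$. Then, there is a set $Q\subseteq H$, determined by $H'$, such that $\Pr[e\in Q]\le\exp(-s)$ for every $e\in H$ and
\[
2|\delta_{H'\cup Q}(U)|\ge(1-\eta)|\delta_H(U)|-C_0s/\eta^3
\]
for every $\alpha$-approximate minimum cut $(U,\overline U)$ of $G$.
\end{lemma}
\begin{proof}
Let $m_j:=2^jC_0s/\eta^3$ for $j\ge0$, where $C_0\ge1$ is chosen below. The inequality is trivial if $|\delta_H(U)|<m_0$. Fix $m=m_j$. Call an $\alpha$-approximate minimum cut of $G$ \emph{relevant} if $m\le|\delta_H(U)|<2m$, and suppose that a relevant cut exists.

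Add the links of $H$ to $G$, each with cost $1/m$. In the new graph, relevant cuts have value at most $\alpha+2$, and the minimum cut value lies between $1$ and $\alpha+2$. We apply Theorem \ref{thm:structure} to this graph with parameter $\alpha+2$. For some $K\ge1$ that depends only on $\alpha$, we obtain the following. Each set $\Gamma(e)$ contains at most $Km$ links. For each relevant cut, $\delta_H(U)$ is partitioned into at most $K^2$ \emph{blocks}. Each block is a clique, and it consists of all links of $H$ between two sets $A,B\in\cU_K$.

Any $N$ links contain at most $KmN$ pairs of neighbors, so one of them has at most $2Km$ neighbors among the others. Hence we can order $H$ so that every link has at most $2Km$ later neighbors. Let $N(e)$ consist of $e$ and its later neighbors in $H$. A \emph{tail at $e$} is a set obtained from a block that contains $e$, for some relevant cut, by removing the links that precede $e$. Since blocks are cliques, the tail is the intersection of the block with $N(e)$. It is therefore determined by the intersections of $A$ and $B$ with the set of at most $6Km$ ends of links in $N(e)$. So there are at most $(7Km)^{2D}$ tails at $e$, where $D$ is the bound of Lemma \ref{lem:vc} for $\cU_K$.

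A tail $T$ is \emph{bad} if $|T\cap H'|<|T|/2-\eta m/(2K^2)$. Since $|T|<2m$, Hoeffding's inequality shows that this has probability at most $\exp(-\eta^2m/(4K^4))$. Let $Q_j$ be the set of links $e$ such that some tail at $e$ is bad.

Every block $S$ has at least $|S|/2-\eta m/(2K^2)$ links in $H'\cup Q_j$. This is clear if $S\subseteq Q_j$. Otherwise, let $e$ be the first link of $S$ outside $Q_j$. All earlier links of $S$ are in $Q_j$, and the rest of $S$ is a tail at $e$, which is not bad. Summing over the blocks of a relevant cut gives
\[
2|\delta_{H'\cup Q_j}(U)|\ge|\delta_H(U)|-\eta m\ge(1-\eta)|\delta_H(U)|.
\]

It remains to bound the probabilities. Let $y:=\eta^2m=2^jC_0s/\eta$. Since $y\ge1/\eta$, we have $m\le y^3$. If $C_0$ is large enough in terms of $K$ and $D$, then
\[
\Pr[e\in Q_j]\le(7Ky^3)^{2D}\exp\Bigl(-\frac{y}{4K^4}\Bigr)\le\exp\Bigl(-\frac{y}{8K^4}\Bigr)\le\exp(-2^{j+1}s).
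\]
The sum of these bounds over $j\ge0$ is at most $\exp(-s)$. We let $Q$ be the union of the sets $Q_j$.
\end{proof}

\thmSampling*
\begin{proof}
Discard the links with $p_e=0$. For every other link, let $i_e\ge0$ be the integer with $p_e/2<2^{-i_e}\le p_e$. We run steps $i=\max_ei_e,\ldots,2,1$ in this order. Link $e$ tosses a fair coin in each step $i\le i_e$. Let $R'$ be the set of links whose coins are all heads. It contains each link $e$ independently with probability $2^{-i_e}$, so we can couple the coins with $R$ in such a way that $R'\subseteq R$.

We maintain a weight for each link $e$, initially $2^{-i_e}$. In step $i$, let $H_i$ be the set of links of weight exactly $2^{-i}$, and let $H_i'$ be the set of those whose coin in this step is heads. Conditioned on the earlier steps, we apply Lemma \ref{lem:half} to $H_i$ with
\[
\eta_i:=2^{-i/4}/12\quad\text{and}\quad s_i:=s+2i,
\]
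and we obtain a set $Q_i$. The links of $Q_i$ get weight $1$, those of $H_i'\setminus Q_i$ get weight $2^{1-i}$, and the other links of $H_i$ get weight $0$. Let $Q$ be the union of the sets $Q_i$. At the end, all weights are $0$ or $1$, and the links of weight $1$ belong to $R'\cup Q$.

Let $(U,\overline U)$ be an $\alpha$-approximate minimum cut. If $\delta_L(U)$ has total weight $z$ before step $i$, then it has total weight at least $(1-\eta_i)z-2^{-i}C_0s_i/\eta_i^3$ after this step. We have $\sum_{i\ge1}\eta_i<1/2$ and
\[
\sum_{i\ge1}2^{-i}C_0s_i/\eta_i^3=12^3C_0\sum_{i\ge1}(s+2i)2^{-i/4}\le Cs
\]
for a constant $C$ that depends only on $\alpha$. The initial weight of $\delta_L(U)$ is at least $p(\delta_L(U))/2$. So its final weight is at least $p(\delta_L(U))/4-Cs$, as required.

Finally, $e\in H_i$ is possible only if $i\le i_e$ and the first $i_e-i$ coins of $e$ are heads. Therefore,
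\[
\Pr[e\in Q]\le\sum_{i=1}^{i_e}2^{i-i_e}\exp(-s-2i)\le\exp(-s)\,p_e.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:approx}}

We will use Theorem \ref{thm:sampling} in the following form.

\begin{corollary}\label{cor:round}
For every $\alpha\ge1$, there is a constant $C_1\ge32$ with the following property. Let $G$ be a connected graph with positive edge costs, $L_1,\ldots,L_t\subseteq L$ be sets of links, $x\in[0,1]^L$, and $\beta\ge C_1\log_2(2t)$. Let $A:=\{e:\beta x_e\ge1\}$, and let $R$ contain each link $e$ independently with probability $\min\{1,\beta x_e\}$. Then, there is a random set $Q$ with $\Pr[e\in Q]\le x_e/4$ for every link $e$ such that
\begin{equation}\label{eq:round}
|\delta_{L_j\setminus A}(U)\cap(R\cup Q)|\ \ge\ \frac\beta4\Bigl(x(\delta_{L_j\setminus A}(U))-\frac1{16}\Bigr)
\end{equation}
for every $j\in[t]$ and every $\alpha$-approximate minimum cut $(U,\overline U)$ of $G$.
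\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:sampling} to each $L_j\setminus A$ with $p:=\beta x$ and $s:=\beta/(64C)$. Draw each of the $t$ repair sets from its conditional distribution given $R\cap(L_j\setminus A)$, and let $Q$ be their union. If $C_1$ is large enough, then $s\ge1$ and $t\beta\exp(-s)\le1/4$.
\end{proof}

Let $w$ denote the prices, and let $\OPT$ be the optimum of a feasible instance. We buy all links of price zero at the outset. Let $w_{\min}$ be the least positive price. Whenever we use Corollary \ref{cor:round}, we take $\beta$ to be an integer. Our algorithms have two phases. The first phase ensures that all cuts that still need links are approximate minimum cuts of one graph. For problems (b) and (d), this phase is the following lemma.

\begin{lemma}\label{lem:first}
Let $u\in(0,1]^L$ take its values in $t$ of the intervals $[2^{-j},2^{1-j})$, $j\ge0$. Suppose that some $F^*\subseteq L$ satisfies $u(\delta_{F^*}(U))\ge1$ for every cut. Then, in expected polynomial time, we can find a set $F$ of expected price $O(\log(2t))\,w(F^*)$ that satisfies $u(\delta_F(U))\ge1/2$ for every cut.
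\end{lemma}
\begin{proof}
Let $F$ be the set of links bought so far. Call a cut \emph{low} if $u(\delta_F(U))<1/2$. Let $\LP(F)$ be the minimum of $w\cdot x$ over $x\in[0,1]^{L\setminus F}$ subject to
\begin{equation}\label{eq:lp}
u(\delta_F(U))+\sum_{e\in\delta_{L\setminus F}(U)}u_ex_e\ge1\qquad\text{for every low cut }(U,\overline U).
\end{equation}
We have $\LP(F)\le w(F^*)$. Let $G_x$ be the graph in which a link $e$ has cost $u_e$ if $e\in F$ and cost $u_ex_e$ otherwise. If $G_x$ has a cut of value less than $1/2$, then this cut violates \eqref{eq:lp}. If not, then every violated constraint comes from a $2$-approximate minimum cut of $G_x$. So we can separate the constraints and compute an optimal $x$ in polynomial time \cite{GLS88}. For this $x$, every cut of $G_x$ has value at least $1/2$.

We apply Corollary \ref{cor:round} to $G_x$ and $x$ with $\alpha=10$ and $\beta=O(\log(2t))$. The sets $L_j$ are the classes of links $e\notin F$ with $u_e\in[2^{-j},2^{1-j})$. We buy the sample $R$ and put $F':=F\cup R$. Define $x'$ on $L\setminus F'$ by $x'_e:=1$ for $e\in Q$ and $x'_e:=x_e/4$ otherwise. We claim that $x'$ is feasible for the linear program of $F'$.

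Let $(U,\overline U)$ be low for $F'$. The links of $F'$ contribute less than $1/2$ to its value in $G_x$. If this value exceeds $5$, then $x/4$ already satisfies the constraint. Otherwise, the cut is a $10$-approximate minimum cut of $G_x$. Since $A\subseteq R$, inequality \eqref{eq:lp} shows that the links outside $F\cup A$ contribute more than $1/2$. Thus $\sum_j2^{-j}x(\delta_{L_j\setminus A}(U))\ge1/4$. By \eqref{eq:round},
\[
u(\delta_{R\cup Q}(U))\ge\frac\beta4\Bigl(\frac14-\frac1{16}\sum_{j\ge0}2^{-j}\Bigr)=\frac\beta{32}\ge1.
\]
This proves the claim.

The claim shows that the expectation of $\LP(F')$ is at most $\LP(F)/2$. The expected price of $R$ is at most $\beta\,\LP(F)$. We repeat this round until no cut is low, at a total expected price of at most $2\beta\,w(F^*)$. While a low cut exists, we have $\LP(F)\ge w_{\min}/2$. By Markov's inequality, more than $i$ rounds are needed with probability at most $2^{1-i}w(F^*)/w_{\min}$. So the expected number of rounds is polynomial in the input size.
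\end{proof}

\thmApprox*
\begin{proof}
In each problem, a set of links is feasible if and only if it \emph{satisfies} every cut, and a satisfied cut stays satisfied when links are added. In (c), a cut is satisfied by $F$ if $\delta_F(U)$ is not contained in a scenario. In (d), we denote the capacities by $\kappa_e$, and we may assume that they are at most $k$.

\medskip\noindent\emph{First phase.} We find a set $F_0$ and a connected graph $G$ such that every cut not satisfied by $F_0$ is an $\alpha$-approximate minimum cut of $G$, for a constant $\alpha$.
\begin{enumerate}[(a)]
\item The graph $G$ is given, and we take $F_0:=\emptyset$.
\item Let $u_e:=1/p$ for safe links and $u_e:=1/(p+q)$ for unsafe links. Obtain $F_0$ from Lemma \ref{lem:first} with $t\le2$, and let $G:=(V,F_0)$ with costs $u$. An unsatisfied cut has value less than $2$, so we can take $\alpha=4$.
\item Let $F_0$ be a cheapest spanning tree, and let $G:=(V,F_0)$ with unit costs. We can take $\alpha=q$.
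\item Let $u_e:=\kappa_e/k$. Obtain $F_0$ from Lemma \ref{lem:first} with $t\le\log_2k+2$, and let $G:=(V,F_0)$ with costs $u$. We can take $\alpha=2$.
\end{enumerate}
In (b) and (d), an optimal solution serves as $F^*$ in the lemma. In all cases, the expected price of $F_0$ is within the claimed ratio. We list the unsatisfied cuts in polynomial time.

\medskip\noindent\emph{Valid inequalities.} Let $F\supseteq F_0$ be the set of links bought so far, and suppose that it is infeasible. A \emph{completion} of $F$ is a subset of $L\setminus F$ whose union with $F$ is feasible. Let $\OPT(F)$ be the least price of a completion. Consider any set $F^+\supseteq F$ and any cut $(U,\overline U)$ that $F^+$ does not satisfy. Write $\Delta:=\delta_{L\setminus F^+}(U)$. The indicator vector $x$ of every completion of $F$ satisfies the following inequality.
\begin{enumerate}[(a)]
\item $x(\Delta)\ge b$, where $b:=f(U)-|\delta_{F^+}(U)|$.
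\item $x(\Delta_{\mathrm{safe}})/a+x(\Delta)/b\ge1$. Here $\Delta_{\mathrm{safe}}$ is the set of safe links in $\Delta$, the number $a$ is $p$ minus the number of safe links in $\delta_{F^+}(U)$, and $b:=p+q-|\delta_{F^+}(U)|$.
\item $x(\Delta)\ge1$.
\item $\sum_{e\in\Delta}\min\{\kappa_e,b\}\,x_e\ge b$, where $b:=k-\kappa(\delta_{F^+}(U))$.
\end{enumerate}
In all cases, $a$ and $b$ are positive integers.

We now fix the sets $L_j$ for Corollary \ref{cor:round}. In (a) and (c), we use the single set $L\setminus F$. In (b), we use $L\setminus F$ and its subset of safe links. In (d), for each $0\le j\le\lceil\log_2k\rceil$, we use the links of $L\setminus F$ with capacity in $[2^j,2^{j+1})$ and also those with capacity at least $2^j$. Let $\beta$ be the least integer allowed by the corollary; in (c), we also require $\beta\ge5(q+1)$. Then $\beta$ is within the claimed ratio.

Call $x\in[0,1]^{L\setminus F}$ \emph{acceptable} if it satisfies the inequalities above for the one set $F^+:=F\cup A$, where $A:=\{e:\beta x_e\ge1\}$. Using the list of cuts, we can test this and return a violated inequality if the test fails. Given a budget, we run the ellipsoid method with this test, as in \cite{CFLP00}. In polynomial time, it either finds an acceptable $x$ within the budget or shows that $\OPT(F)$ exceeds the budget. Trying the budgets $w_{\min},2w_{\min},4w_{\min},\ldots$ in turn, we find an acceptable $x$ with $w\cdot x\le2\,\OPT(F)$.

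\medskip\noindent\emph{Second phase.} We apply Corollary \ref{cor:round} to $G$ and this $x$, and we buy the sample $R\supseteq A$. We claim that $F\cup R\cup Q$ is feasible. Let $(U,\overline U)$ be a cut that $F^+=F\cup A$ does not satisfy. It is an $\alpha$-approximate minimum cut of $G$, so \eqref{eq:round} applies to it. We recall that $\beta\ge32$.
\begin{enumerate}[(a)]
\item The set $R\cup Q$ contains at least $8(b-1/16)\ge b$ links of $\Delta$.
\item We have $x(\Delta_{\mathrm{safe}})\ge a/2$ or $x(\Delta)\ge b/2$. So $R\cup Q$ contains at least $a$ links of $\Delta_{\mathrm{safe}}$ or at least $b$ links of $\Delta$.
\item The set $R\cup Q$ contains at least $15\beta/64\ge q+1$ links of $\Delta$, and no scenario contains them all.
\item Let $J:=\lceil\log_2b\rceil$. If the links of $\Delta$ with capacity at least $2^J$ have total $x$-value at least $1/2$, then $R\cup Q$ contains one of them. Otherwise, let $\xi_j$ be the total $x$-value of the links of $\Delta$ with capacity in $[2^j,2^{j+1})$. The inequality for (d) gives $\sum_{0\le j<J}2^j\xi_j\ge b/4$. Also, $\sum_{0\le j<J}2^j<2b$. Hence the capacity of $\Delta\cap(R\cup Q)$ is at least $(\beta/4)(b/4-b/8)\ge b$.
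\end{enumerate}
In each case the cut is satisfied, which proves the claim.

It follows that $\OPT(F\cup R)\le w(Q)$, whose expectation is at most $w\cdot x/4\le\OPT(F)/2$. The expected price of $R$ is at most $2\beta\,\OPT(F)$. We replace $F$ by $F\cup R$ and repeat until $F$ is feasible. The total expected price of this phase is at most $4\beta\,\OPT$. While $F$ is infeasible, we have $\OPT(F)\ge w_{\min}$. As in Lemma \ref{lem:first}, the expected number of rounds is therefore polynomial in the input size.
\end{proof}

\section{An Open Problem}

We do not obtain a constant ratio for the capacitated $k$-edge-connected spanning subgraph problem. The remaining factor of $\log\log k$ comes from a union bound over the $O(\log k)$ scales of capacity. A natural way to remove it would be to extend Theorem \ref{thm:structure} to a setting in which each cut sees only the links whose capacity exceeds its own deficit. Does this problem admit a constant-factor approximation?

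\end{document}
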